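\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hu}{\hat{u}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\Hom}{\operatorname{Hom}}
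\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Resurgent solutions to Riemann-Hilbert problems]{Resurgent solutions to the Riemann-Hilbert problems of Donaldson-Thomas theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Bridgeland's Riemann-Hilbert problem, to all exponential orders at the origin, for an arbitrary framed variation of BPS structures. No growth condition is needed, and the solution is defined over the whole base. It has a $\tau$-function whose genus expansion is resurgent, and the Donaldson-Thomas invariants appear as coefficients of the poles of the Borel transform.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{RH} Bridgeland proposed to encode the Donaldson-Thomas (DT) invariants of a three-dimensional Calabi-Yau category in a single function on its space of stability conditions. One first solves a Riemann-Hilbert problem in an auxiliary variable $t$, with jumps prescribed by the invariants, and then forms a $\tau$-function from the solution. The expansion of $\log\tau$ at $t=0$ should be a divergent series, like the genus expansion of the topological string, and the DT invariants should be its Stokes constants. He carried this out for finite, uncoupled, integral BPS structures. In this paper we construct such a series for every framed variation of BPS structures.

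There are three difficulties. Firstly, the jumps do not commute in general, so the problem is non-linear. Secondly, it can only be stated when the invariants grow at most exponentially. This condition is expected to fail for the derived category of a compact Calabi-Yau threefold, where black hole entropy predicts growth of the form $\exp(c\|\gamma\|^2)$ in the charge $\gamma$; see \cite{PV}. Thirdly, the answer should be holomorphic on the whole space of stability conditions, although the invariants jump along walls which may be dense.

We deal with the second point by imposing the jumps modulo functions which decay faster than every exponential $e^{-N/|t|}$. Such functions have no effect on singularities in the Borel plane. We prove that the resulting problem always has a global solution, and determine exactly how far it is from being unique (Theorem \ref{one}). The solution can be chosen to be symplectic, and it then has a $\tau$-function, defined by Bridgeland's equation with one additional quadratic term (Theorem \ref{two}). The outcome is a sequence of holomorphic functions $F_2,F_3,\dots$ on the base of the variation. At each point the Borel transform
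\[\cB F(\zeta)=\sum_{g\geq 2}\frac{F_g}{(2g-3)!}\,\zeta^{2g-3}\]
converges near the origin and is endlessly continuable. At a very general point it has the singularity
\[\cB F(\zeta)\sim \pm\frac{\DT(\gamma)}{4\pi^2}\cdot\frac{Z(\gamma)}{(\zeta-Z(\gamma))^2}\]
at the central charge of every class with $\DT(\gamma)\neq 0$ (Theorem \ref{three}). Thus one series with holomorphic coefficients contains the DT invariants for all stability conditions at once. The result applies to any category for which DT theory provides a variation of BPS structures. In particular, the growth of the invariants is no obstacle for compact Calabi-Yau threefolds, on which stability conditions are now known to exist \cite{Li}.

The problem of \cite{RH} has been solved for various uncoupled structures \cite{Bar,con,BT,Ko}, and for coupled structures coming from quadratic differentials \cite{All,BM}. The closest general results are those of Kontsevich and Soibelman \cite{KS2}. They associate formal series to stability data satisfying an analyticity condition, and conjecture that these series are resurgent. The idea of a holomorphic generating function for DT invariants is due to Joyce \cite{Jo}, and was related to Stokes phenomena in \cite{BTL}. That construction works for abelian categories, but for triangulated categories it leads to infinite sums which are not known to converge. In the opposite direction, Tulli \cite{Tu} looks for resurgent series starting from a given Joyce structure. In physics, DT invariants are conjectured to be the Stokes constants of the topological string itself \cite{DK,GKKM}.

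We should be clear about what is not proved. We impose no condition at $t=\infty$, so we do not solve the problem of \cite{RH} in its literal form, and we do not single out a preferred solution. Only the behaviour of the $F_g$ for large $g$ is constrained. We do not claim that they can be chosen invariant under auto-equivalences, or that they agree with Gromov-Witten potentials.

\subsection*{Plan of the paper}
Section \ref{conv} fixes our conventions, and Section \ref{summary} states the results. The Riemann-Hilbert problem is formulated in Section \ref{problem}, solved locally in Section \ref{local}, and solved globally in Section \ref{global}. In Section \ref{tausec} we construct the $\tau$-function, and in Section \ref{borel} we analyse its Borel transform. Appendix \ref{stein} proves a convexity property of the space of BPS structures which is used in Section \ref{global}.

\section{BPS structures: conventions}\label{conv}

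In this section we recall what we need from \cite{RH,KS1}.

\subsection{Definitions}
Fix a lattice $\Gamma$ of rank $n$ with an integral skew-symmetric form $\la-,-\ra$. We assume that the form is non-degenerate. This can always be arranged by doubling the lattice \cite[Section 2.8]{RH}, which leaves the nonzero invariants and their central charges unchanged. We fix a Euclidean norm on $\Gamma_\bR$ and give
\[V=\Hom_\bZ(\Gamma,\bC)\]
the dual Hermitian norm. There is a skew-symmetric form $\omega$ on $V$ defined by $\omega(\la\gamma,-\ra,v)=v(\gamma)$. Writing $z$ for a variable point of $V$, the corresponding symplectic form is $\varpi=\frac12\,\omega(dz\wedge dz)$.

A BPS structure $p=(Z,\Omega)$ consists of a central charge $Z\in V$ and a map $\Omega\colon\Gamma\setminus\{0\}\to\bQ$, such that $\Omega(-\gamma)=\Omega(\gamma)$ and
\[c(p)=\inf\big\{|Z(\gamma)|/\|\gamma\| : \Omega(\gamma)\neq0\big\}>0.\]
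We exclude the trivial case $\Omega=0$. A class $\gamma$ is active if $\Omega(\gamma)\neq 0$, and a ray in $\bC^*$ is active if it contains the central charge of an active class. The structure is generic if any two active classes on the same ray pair to zero. The DT invariants are
\[\DT(\gamma)=\sum_{\gamma=k\alpha,\ k\geq1}k^{-2}\,\Omega(\alpha).\]

The twisted torus $\bT$ consists of the maps $\xi\colon\Gamma\to\bC^*$ with $\xi(\alpha+\beta)=(-1)^{\la\alpha,\beta\ra}\xi(\alpha)\xi(\beta)$. Those with values in $\{\pm1\}$ are called quadratic refinements. The functions $x_\gamma(\xi)=\xi(\gamma)$ have Poisson brackets $\{x_\alpha,x_\beta\}=\la\alpha,\beta\ra x_\alpha x_\beta$.

\subsection{BPS automorphisms}
By a cone we mean a closed convex cone $C\subset\Gamma_\bR$ containing no line. The formal sums of the $x_\gamma$ with $0\neq\gamma\in C\cap\Gamma$ form a pro-nilpotent Lie algebra, whose group we denote by $G_C$. We view an element $S\in G_C$ as a formal Poisson self-map of $\bT$. It takes the form
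\begin{equation}\label{sgamma}
S^*(x_\beta)=x_\beta\cdot\exp\Big(\sum_{\gamma}s_\gamma(\beta)\,x_\gamma\Big),\qquad s_\gamma\in V.
\end{equation}
A truncation of $G_C$ is a nilpotent quotient obtained by choosing a linear form which is positive on $C\setminus\{0\}$, and discarding the classes on which it exceeds a given bound. Only finitely many classes survive.

A BPS structure $p$ assigns to each ray $\ell$ the element $\bS_p(\ell)$ given by
\[\bS_p(\ell)^*=\exp\Big\{-\sum_{Z(\gamma)\in\ell}\DT(\gamma)\,x_\gamma,\ -\ \Big\}.\]
Suppose that $r,r'$ are non-active rays bounding a sector of angle less than $\pi$. If $r'$ lies clockwise of $r$, we let $\bS_p(r',r)$ be the composition of the $\bS_p(\ell)$ over the sector, applied in the order in which they are met in going from $r$ to $r'$. We put $\bS_p(r,r')=\bS_p(r',r)^{-1}$. For three non-active rays in an open half-plane we have
\begin{equation}\label{cocycle}
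\bS_p(r'',r')\circ\bS_p(r',r)=\bS_p(r'',r).
\end{equation}

\subsection{The universal variation}
A framed variation of BPS structures over a complex manifold $M$ is a family $(Z_p,\Omega_p)_{p\in M}$ such that $Z_p$ is holomorphic, $c(p)$ is locally bounded away from zero, and the wall-crossing formula holds \cite[Appendix A]{RH}. We use this formula in the following form. Suppose that, for $p$ in some open set, the classes contributing to $\bS_p(r',r)$ lie in a cone $C$ on which $Z_p$ vanishes only at the origin. Then in any truncation of $G_C$, the element $\bS_p(r',r)$ is locally constant on the set where $r$ and $r'$ miss the central charges of the surviving classes.

\begin{fact}\label{KS}
Let $p$ be a BPS structure. Over the ball $B_p=\{z\in V:\|z-Z_p\|<c(p)\}$ there is a variation which has central charge $z$ at the point $z$, and which equals $p$ at the centre. Any class which is active at some point of $B_p$ satisfies
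\begin{equation}\label{support}
|Z_p(\gamma)|\geq c(p)\,\|\gamma\|.
\end{equation}
Moreover, a framed variation over a connected base is determined by its central charges and its value at one point.
\end{fact}

This is Kontsevich and Soibelman's deformation theorem \cite[Section 2.3, Theorem 3 and its proof]{KS1}, applied to the quadratic form $|Z_p(\gamma)|^2-c(p)^2\|\gamma\|^2$. This form is non-negative on the active classes of $p$, and negative definite on the kernel of each $z\in B_p$. For the last assertion see also \cite[Appendix A.7]{RH}.

Let $\cM$ be the set of all BPS structures on $\Gamma$. By Fact \ref{KS} the balls $B_p$ are charts making $\cM$ a Hausdorff complex manifold, on which the central charge $z\colon\cM\to V$ is a local isomorphism. Every framed variation over a manifold $M$ is pulled back from $\cM$ along a holomorphic map. We can therefore work on $\cM$ throughout. The group $\bC^*$ acts on $\cM$ by rescaling the central charge, and we write $E$ for the corresponding Euler vector field.

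\section{Summary of the results}\label{summary}

In this section we state our theorems. One definition is given only roughly here, and is made precise in Section \ref{problem}.

\subsection{Existence and uniqueness}
Fix a point $\xi\in\bT$. The problem of \cite{RH} asks, for each non-active ray $r$, for a map $X_r$ from the open half-plane $\bH_r$ centred on $r$ to $\bT$, such that
\[X_{r'}=\bS_p(r',r)(X_r),\qquad \exp(z/t)\cdot X_r\to\xi\ \text{ as }t\to0.\]
We write
\[X_r=\xi\cdot\exp(-u_r/t),\qquad u_r=z+O(t^2)\in V,\]
and require the first relation to hold modulo $e^{-N/|t|}$ for every $N$. The $u_r$ then have a common asymptotic expansion, which we call a formal solution (Definition \ref{formal}).

For an open subset $U\subset\cM$, let $\hG(U)$ be the set of formal series
\[\hu=z+\sum_{k\geq2}u_k\,t^k,\qquad u_k\colon U\to V\text{ holomorphic}.\]
It is a group under substitution in the variable $z$, defined by Taylor expansion. We call a series $\sum f_kt^k$ \emph{Borel-entire} if for every $R>0$ there is, locally on $U$, a bound $|f_k|\leq C\,k!\,R^{-k}$. The Borel-entire elements form a subgroup $\cE(U)\subset\hG(U)$, by Lemma \ref{RS} below.

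\begin{thm}\label{one}
For every $\xi\in\bT$ there is a formal solution $\hu\in\hG(\cM)$ defined on the whole space of BPS structures. The formal solutions on an open subset $U\subset\cM$ are precisely the series $\hu\circ T$ with $T\in\cE(U)$.
\end{thm}

\subsection{Tau functions}
We call a formal solution \emph{normalised} if it is homogeneous, even and symplectic:
\[\hu(\lambda p,\lambda t)=\lambda\,\hu(p,t),\qquad \hu(p,-t)=\hu(p,t),\qquad \hu^*\varpi=\varpi.\]
We put $y=(z-\hu)/t$. This is the expansion of the function denoted $\log Y$ in \cite{RH}.

\begin{thm}\label{two}
Suppose that $\xi$ is a quadratic refinement. Then there is a normalised formal solution on $\cM$. For any such solution the equation
\begin{equation}\label{tau}
2\pi i\cdot d\log\tau=\frac{\partial}{\partial t}\Big(\omega(y,dz)-\frac t2\,\omega(y,dy)\Big)
\end{equation}
has a solution $\log\tau=F_1+\sum_{g\geq2}F_g\,t^{2g-2}$, where $dF_1$ is a closed holomorphic one-form on $\cM$, and each $F_g$ with $g\geq2$ is a holomorphic function on $\cM$, homogeneous of degree $2-2g$.
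\end{thm}

Without the quadratic term, \eqref{tau} is the defining equation of \cite[Section 3.4]{RH}. That term vanishes for the uncoupled solutions found there, because $y$ then takes values in an isotropic subspace. The principle that $d\log\tau$ should be built from symplectic potentials is taken from \cite{tau}.

\subsection{Resurgence}
The Borel transform of a series $f=\sum_{k\geq 0} f_kt^k$ is $\cB f=\sum_{k\geq1}f_k\,\zeta^{k-1}/(k-1)!$. Given $p=(Z,\Omega)$ and $a\geq0$, consider the set
\[\Lambda_a=\Big\{Z(\gamma_1)+\dots+Z(\gamma_l) :\ l\geq0,\ \gamma_i\text{ active},\ \sum_i|Z(\gamma_i)|\leq a\Big\}\subset\bC.\]
It is finite because $c(p)>0$.

\begin{thm}\label{three}
Let $F=\sum_{g\geq2}F_gt^{2g-2}$ be as in Theorem \ref{two}, evaluated at a point $p\in\cM$.
\begin{itemize}
\item[(i)] The series $\cB F$ converges near $\zeta=0$. It continues analytically along every path of length less than $L$ which starts at $0$ and thereafter avoids $\Lambda_{2L}$. The same holds for $\cB y$, for any formal solution.
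\item[(ii)] Suppose that $p$ is generic. Then $\cB F$ continues along the clockwise side of any ray $\ell$, with singularities only at sums of active central charges lying on $\ell$. At such a point $w$,
\begin{equation}\label{pole}
\cB F(\zeta)=\frac{w}{4\pi^2(\zeta-w)^2}\sum_{Z(\gamma)=w}\xi(\gamma)\DT(\gamma)+O\big(|\zeta-w|^{-1}\big).
\end{equation}
\end{itemize}
\end{thm}

For example, suppose that the only active classes are $\pm\gamma$, with $\Omega(\gamma)=\xi(\gamma)=1$. The Barnes $G$-function solution of \cite{RH} has
\[F_g=\frac{B_{2g}}{2g(2g-2)}\Big(\frac{2\pi i}{Z(\gamma)}\Big)^{2g-2}.\]
Euler's formula for $B_{2g}$ shows directly that $\cB F$ has the poles \eqref{pole}, with $\DT(k\gamma)=k^{-2}$.

Recall that a variation is miniversal if $p\mapsto Z_p$ is a local isomorphism, as it is on a space of stability conditions.

\begin{cor}
For any framed variation of BPS structures over a complex manifold $M$, with possibly degenerate form $\la-,-\ra$, there are holomorphic functions $F_g\colon M\to\bC$ satisfying the conclusions of Theorem \ref{three}. If the variation is miniversal, these functions and the central charge determine the DT invariants at every point of $M$.
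\end{cor}

\begin{proof}
Double the lattice if necessary, and pull back the $F_g$ from $\cM$. In the miniversal case, outside a countable union of real hypersurfaces, $Z_p$ is injective on the original lattice and only proportional classes share a ray. At such points \eqref{pole} determines each $\DT(\gamma)$. Fact \ref{KS} then determines the invariants everywhere.
\end{proof}

\section{The Riemann-Hilbert problem}\label{problem}

In this section we set up the problem and prove the uniqueness statement of Theorem \ref{one}. We fix $\xi\in\bT$ and $p\in\cM$.

\subsection{Functions to all exponential orders}
Let $S^1$ be the circle of directions at $t=0$. We identify a sector with the corresponding arc. A sectorial neighbourhood of $\theta\in S^1$ is a set of the form
\[\big\{(z,t):\ \|z-Z_p\|<\epsilon,\ \ 0<|t|<\epsilon,\ \ |\arg t-\theta|<\epsilon\big\}.\]
Let $\cA$ be the sheaf on $S^1$ of germs of bounded holomorphic functions on such sets, and let $\cA_N\subset\cA$ be the ideal of germs which are $O(e^{-N/|t|})$. We define
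\[\cQ=\varprojlim_N\,\cA/\cA_N.\]
Thus a section of $\cQ$ is given, for each $N$, by local representatives which agree modulo $\cA_N$. Their domains may shrink as $N$ increases. By Cauchy's estimates, $\partial/\partial z$ and $t^2\partial/\partial t$ act on $\cQ$.

Let $\cG\subset V\otimes\cQ$ be the subsheaf of sections whose representatives have the form $z+O(t^2)$. For small $t$ these are maps close to the identity. On smaller sectorial neighbourhoods they can be composed and inverted, and Cauchy's estimates show that both operations respect congruence modulo $\cA_N$. Hence $\cG$ is a sheaf of groups.

The following is a form of the Ramis-Sibuya theorem; see \cite{LR}.

\begin{lemma}\label{RS}
Let $N>0$. The local representatives $f$ of a global section of $\cA/\cA_N$ have a common asymptotic expansion $\sum f_k(z)t^k$, and on small sectorial neighbourhoods
\begin{equation}\label{gevrey}
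\Big|f-\sum_{k<K}f_kt^k\Big|\leq C\,K!\,(|t|/N)^K\quad\text{for all }K\geq1.
\end{equation}
Taking expansions identifies $\cQ(S^1)$ with the space of series which are Borel-entire at $p$.
\end{lemma}

\begin{proof}
Choose representatives $f^{(j)}$ on a cyclic cover by sectors, and a small point $t_j$ in each overlap. By Cauchy's formula, each $f^{(i)}$ is the sum of a function holomorphic at $t=0$, independent of $i$, and the integrals
\[\frac{1}{2\pi i}\int_0^{t_j}\frac{(f^{(j+1)}-f^{(j)})(z,t')}{t'-t}\,dt'.\]
By moving the paths inside the overlaps we can assume that $|t'|/|t'-t|$ is bounded. Expanding the kernel in powers of $t$, and using $\int_0^\infty e^{-N/s}s^{-K-1}ds=(K-1)!\,N^{-K}$, gives \eqref{gevrey}.

It follows that the expansion of a global section of $\cQ$ is Borel-entire. If the expansion vanishes, then taking $K$ close to $N/|t|$ shows that $f\in\cA_{N/2}$. Since $N$ is arbitrary the section is zero.

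Conversely, given a Borel-entire series $f$, consider the functions
\[f_0+\int_0^{Re^{i\theta}}e^{-\zeta/t}\,\cB f(\zeta)\,d\zeta,\qquad |\arg t-\theta|<\pi/3.\]
They have expansion $f$, and they agree modulo $\cA_N$ as $\theta$ and $R\geq 2N$ vary.
\end{proof}

Asymptotic expansion is compatible with composition. So $\cG(S^1)$ is identified with the series $z+O(t^2)$ which are Borel-entire at $p$, and $\cE(U)$ is indeed a group.

\subsection{Statement of the problem}
Call a direction $\theta$ admissible for a cone $C$ if $\Re(e^{-i\theta}Z_p(v))>0$ for all nonzero $v\in C$. For $S\in G_C$ as in \eqref{sgamma}, put
\[S^\flat(z,t)=z-t\sum_\gamma s_\gamma\,\xi(\gamma)\,e^{-z(\gamma)/t}.\]
Near an admissible direction, all but finitely many terms lie in any given $\cA_N$. So $S^\flat$ is a section of $\cG$ over the admissible directions, however fast the $s_\gamma$ grow. It is the lift of $S$ through the map $z\mapsto\xi\cdot\exp(-z/t)$. Substituting $x_\gamma=\xi(\gamma)e^{-z(\gamma)/t}$ in the corresponding identities of formal series gives
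\begin{equation}\label{flat}
(S_1\circ S_2)^\flat=S_1^\flat\circ S_2^\flat,\qquad (S^\flat)^*\varpi=\varpi.
\end{equation}
Since $c(p)>0$, the element $\bS_p(r',r)$ lies in the group of a cone for which all directions in $\bH_r\cap\bH_{r'}$ are admissible.

\begin{problem}\label{RHP}
For each non-active ray $r$ of $p$, find a section $u_r\in\cG(\bH_r)$, such that
\[u_{r'}=\bS_p(r',r)^\flat\circ u_r\quad\text{on }\bH_r\cap\bH_{r'}.\]
\end{problem}

This is conditions (RH1) and (RH2) of \cite[Section 4.2]{RH}, read in the sheaf $\cQ$ and with $z$ as a parameter. The differences $u_{r'}-u_r$ are exponentially small. By compactness of $S^1$, finitely many representatives of the $u_r$ define a global section of $V\otimes\cA/\cA_N$ for some small $N>0$. So by Lemma \ref{RS} a solution has an asymptotic expansion which is independent of $r$.

\begin{defn}\label{formal}
A series $\hu\in\hG(U)$ is a \emph{formal solution} if its germ at each point $p\in U$ is the asymptotic expansion of a solution to Problem \ref{RHP} for $p$.
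\end{defn}

\subsection{Uniqueness}

\begin{prop}\label{unique}
Let $\hu$ be a formal solution on $U$. A series $\hu'\in\hG(U)$ is a formal solution if and only if $\hu^{-1}\circ\hu'\in\cE(U)$.
\end{prop}

\begin{proof}
If $(u_r)$ and $(u'_r)$ solve Problem \ref{RHP} at $p$, the sections $u_r^{-1}\circ u'_r$ agree on overlaps, and so define an element of $\cG(S^1)$. Conversely, if $T\in\cG(S^1)$, then $(u_r\circ T)$ is a solution. Now apply Lemma \ref{RS}.
\end{proof}

The same argument shows that a solution $(u_r)$ is determined by its expansion. Note that both this proof and that of Lemma \ref{RS} remain valid if our functions depend on further holomorphic parameters besides $z$.

\section{Local solutions}\label{local}

In this section we show that each point $p_0\in\cM$ has a neighbourhood carrying a formal solution. The wall-crossing formula reduces the problems at all nearby points to a single problem with finitely many jumps. We solve that by the method of the Malgrange-Sibuya theorem \cite{LR}.

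\subsection{Reduction to finitely many jumps}
Put $c=c(p_0)$, and let $U\subset U'$ be the balls about $p_0$ of radii $c/20$ and $c/10$. Cover $\bC^*$ by the sectors
\[J_j=\{t:|\arg t-j\pi/4|<\pi/6\},\qquad j\in\bZ/8.\]
Only consecutive sectors meet. Let $C_j$ be the cone generated by those $v\in\Gamma_\bR$ with
\[|Z_{p_0}(v)|\geq c\|v\|,\qquad|\arg Z_{p_0}(v)-j\pi/4|\leq\pi/6+1/10.\]
By \eqref{support}, if $\gamma$ is active at a point $p\in U$ and $Z_p(\gamma)\in J_j$, then $\gamma\in C_j$. If $v$ is one of the generators, $z\in U'$ and $t\in J_j$, then $|z(v)|\geq\frac9{10}c\|v\|$, and the angle between $z(v)$ and $t$ is less than $5/4$. Hence
\begin{equation}\label{decay}
\Re\big(z(v)/t\big)\geq\frac{c\,\|v\|}{4|t|},\qquad v\in C_j,\ \ z\in U',\ \ t\in J_j.
\end{equation}

The next lemma is a version of the description of stability data by cyclic covers in \cite[Section 2]{KS2}.

\begin{lemma}\label{potential}
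There are elements $g_j(p,r)\in G_{C_j}$, defined for $p\in U$ and rays $r\subset J_j$ which are non-active for $p$, such that
\[\bS_p(r',r)=g_j(p,r')\circ g_j(p,r)^{-1}.\]
They can be chosen so that $h_j=g_{j+1}(p,r)^{-1}\circ g_j(p,r)\in G_{C_j+C_{j+1}}$ is independent of $p$ and of $r\subset J_j\cap J_{j+1}$.
\end{lemma}

\begin{proof}
Work in a truncation of $G_{C_j}$. Each point of $U$ lies in a small ball on which some ray $r_*\subset J_j$ misses the central charges of all surviving classes. On this ball consider the function
\[(p,r)\mapsto\bS_p(r,r_*).\]
By \eqref{cocycle} and the wall-crossing formula, the functions obtained from two such balls differ on the overlap by right multiplication by a constant. Since $U$ is simply connected, we can multiply them on the right by constants so that they agree. The result is unique if we require it to be the identity at a fixed pair $(p_0,r_0)$. It is therefore compatible with change of truncation, and in the limit we obtain $g_j$. The first formula follows from \eqref{cocycle}.

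For the second claim, work in a truncation of $G_{C_j+C_{j+1}}$. Locally we can use the same ray $r_*\subset J_j\cap J_{j+1}$ for both $g_j$ and $g_{j+1}$. Then $h_j$ is the ratio of two constants.
\end{proof}

\subsection{Realising the jumps}
We now represent $h_j^\flat$ by an actual function, as in the Borel-Ritt theorem. Let $s_\gamma$ be the coefficients \eqref{sgamma} of $h_j$, and let $\theta_j$ bisect the sector $J_j\cap J_{j+1}$, which has angle $\pi/12$. Choose $\epsilon_\gamma>0$ with $\sum\epsilon_\gamma\|s_\gamma\xi(\gamma)\|\leq1$, and set
\[\sigma_j(z,t)=-t\sum_\gamma s_\gamma\,\xi(\gamma)\,\Big(1-\exp\big(-\epsilon_\gamma e^{2i\theta_j}/t^2\big)\Big)\,e^{-z(\gamma)/t}\]
on $U'\times(J_j\cap J_{j+1})$. We have $|1-e^{-a}|\leq|a|$ when $\Re a\geq0$. So by \eqref{decay} the terms with $\|\gamma\|\geq L$ contribute at most $|t|^{-1}e^{-cL/4|t|}$. In particular $\sigma_j$ is holomorphic and exponentially small. Each factor in large brackets is congruent to $1$ modulo every $\cA_N$. Hence $z+\sigma_j$ represents $h_j^\flat$ at every point of $U$.

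\subsection{Solving the jump equations}
Let $J_j^\rho$ be the part of $J_j$ where $|t|<\rho$.

\begin{lemma}\label{MS}
For small $\rho>0$ there are holomorphic maps $v_j\colon U\times J_j^\rho\to V$ such that $\|v_j\|\leq|t|^2$ and
\[v_{j+1}-v_j=\sigma_j(z+v_j,t).\]
\end{lemma}

\begin{proof}
First consider the linear equations $v_{j+1}-v_j=\phi_j$, where the $\phi_j$ are holomorphic and $\|\phi_j\|\leq A|t|^3$. Take a smooth partition of unity $\chi_j(\arg t)$ subordinate to the $J_j$, and put $b_j=\chi_{j-1}\phi_{j-1}-\chi_{j+1}\phi_j$. Then $b_{j+1}-b_j=\phi_j$. So $\mu=\partial b_j/\partial\bar t$ is independent of $j$, and $\|\mu\|\leq CA|t|^2$. The functions
\[v_j=b_j-\frac{t^2}{\pi}\int_{|t'|<\rho}\frac{\mu(z,t')}{t'^{\,2}\,(t-t')}\,d\operatorname{area}(t')\]
are holomorphic and solve the equations. They depend linearly on $(\phi_j)$, and $\|v_j\|\leq C'\rho A|t|^2$ with $C'$ independent of $\rho$.

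Now consider the complete metric space of holomorphic tuples $(v_j)$ with $\sup\|v_j\|/|t|^2\leq1$. Apply the above construction to $\phi_j=\sigma_j(z+v_j,t)$. For small $\rho$ the point $z+v_j$ stays in a fixed compact subset of $U'$, on which $\sigma_j$ and its $z$-derivative are exponentially small. So we can assume that $\|\phi_j\|\leq|t|^3$, and that $\|\phi_j-\phi'_j\|\leq|t|\cdot\|v_j-v'_j\|$ for any two tuples. If also $C'\rho<1$ we obtain a contraction, whose fixed point is the required tuple.
\end{proof}

\begin{prop}\label{localsol}
There is a formal solution on $U$.
\end{prop}

\begin{proof}
The maps $u_j=z+v_j$ have exponentially small differences, so they share an expansion $\hu\in\hG(U)$. At each point $p\in U$ they satisfy $u_{j+1}=h_j^\flat\circ u_j$ in $\cG$.

Let $r$ be non-active for $p$. Near a direction $\theta\in\bH_r\cap J_j$, choose a non-active ray $r'\subset J_j$ and set
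\[u_r=\bS_p(r,r')^\flat\circ g_j(p,r')^\flat\circ u_j.\]
Both rays lie in the open half-plane centred on $\theta$, so $\theta$ is admissible for all the cones involved. By \eqref{cocycle}, \eqref{flat} and the first part of Lemma \ref{potential}, the result does not depend on $r'$. By the second part it does not depend on $j$. We obtain sections $u_r\in\cG(\bH_r)$ with expansion $\hu$, and they solve Problem \ref{RHP} by \eqref{cocycle}.
\end{proof}

\section{Global solutions}\label{global}

In this section we complete the proof of Theorem \ref{one}. Let $M$ be a connected component of $\cM$. It is a Stein manifold by Proposition \ref{steinprop}. Cartan's Theorem B would allow us to glue the local solutions order by order in $t$. The point is to do this with estimates which keep the corrections Borel-entire.

\subsection{The gluing problem}
Put $m=n+3$ and $K=2m+2$. By Proposition \ref{localsol} there is a locally finite cover of $M$ by relatively compact balls $U_\alpha$, with formal solutions $\hu_\alpha$ defined near their closures. Polynomials in $t$ are Borel-entire. So after composing $\hu_\alpha$ with a truncation of its inverse we can assume that $\hu_\alpha=z+O(t^K)$. By Proposition \ref{unique} the series
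\[T_{\alpha\beta}=\hu_\alpha^{-1}\circ\hu_\beta=z+\sum_{k\geq K}T_{\alpha\beta,k}\,t^k\]
are Borel-entire. It is enough to find $f_\alpha\in\cE(U_\alpha)$ with
\begin{equation}\label{glue}
f_\beta=f_\alpha\circ T_{\alpha\beta},
\end{equation}
since the formal solutions $\hu_\alpha\circ f_\alpha^{-1}$ then agree on overlaps. Note that \eqref{glue} is linear in the unknowns.

\subsection{A weight function}
Fix a smooth partition of unity $\chi_\alpha$ with compact supports in the $U_\alpha$. We control all orders in $t$ using powers of one function. Weights of this kind are standard in the theory of holomorphic functions with growth conditions \cite{Fe}.

\begin{lemma}\label{weight}
There is a continuous function $\delta\colon M\to(0,1]$ with the following properties.
\begin{itemize}
\item[(a)] The function $-\log\delta$ is plurisubharmonic. The ball of radius $\delta(p)$ about $p$ exists in $M$, and $\delta(q)\geq\delta(p)-\|Z_q-Z_p\|$ for $q$ in this ball.
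\item[(b)] This ball is contained in $U_\alpha$ whenever $p\in\supp\chi_\alpha$.
\item[(c)] We have $\delta\cdot(1+\|z\|^2)\leq1$, \ $\delta\cdot\sum|\bar\partial\chi_\alpha|\leq1$, and $\int_M\delta^2\leq1$.
\item[(d)] There is a Borel-entire series $\sum_{k\geq K} a_kt^k$ with constant non-negative coefficients, such that $\|T_{\alpha\beta,k}\|\leq a_k\,\delta^{m+1-k}$ on $U_\alpha\cap U_\beta$ for all $\alpha,\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ be a continuous plurisubharmonic function on $M$. The set $\{(p,w):|w|<e^{-\psi(p)}\}$ is a Stein Riemann domain over $V\times\bC$. Let $\delta(p)$ be the boundary distance of the point $(p,0)$ in it. Then (a) holds by \cite[Theorem 5.4.6]{Ho}, and $\delta\leq e^{-\psi}$. Taking $\psi$ to be a rapidly increasing convex function of a plurisubharmonic exhaustion, we can make $\delta$ smaller than any prescribed positive continuous function. Since the cover is locally finite, this gives (b) and (c).

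For (d), enumerate the non-empty overlaps by $i=1,2,\dots$, and let $b_{i,k}$ be the supremum of $(\|T_{\alpha\beta,k}\|/k!)^{1/k}$ on the $i$th overlap. For each $i$ we have $b_{i,k}\to0$ as $k\to\infty$. We can require that $\delta^{1/2}\sup_kb_{i,k}\leq1/i$ on the $i$th overlap. Since $k-m-1\geq k/2$ for $k\geq K$, the bound in (d) then holds with
\[a_k=k!\,\Big(\sup_i\,\min(b_{i,k},1/i)\Big)^k.\]
The supremum tends to zero as $k\to\infty$, so the series is Borel-entire.
\end{proof}

We shall use the following consequence of (a). On the ball of radius $\delta(p)/(k+1)$ about $p$,
\begin{equation}\label{slow}
\delta^{-j}\leq e\cdot\delta(p)^{-j}\quad\text{for }0\leq j\leq k.
\end{equation}

\begin{lemma}\label{cousin}
Let $k\geq K$. Suppose that $\phi_{\alpha\beta}\colon U_\alpha\cap U_\beta\to V$ is an additive holomorphic cocycle with $\|\phi_{\alpha\beta}\|\leq\delta^{m-k}$ on $\supp\chi_\alpha\cap U_\beta$. Then $\phi_{\alpha\beta}=\phi_\beta-\phi_\alpha$ for holomorphic maps $\phi_\alpha\colon U_\alpha\to V$ satisfying
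\[\|\phi_\alpha\|\leq C_0\,k^n\,\delta^{-k},\]
where $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $l=k-m$ and $b_\beta=\sum_\alpha\chi_\alpha\phi_{\alpha\beta}$. Then $b_\beta-b_\alpha=\phi_{\alpha\beta}$ and $\|b_\beta\|\leq\delta^{-l}$. The forms $\bar\partial b_\beta$ glue to a $\bar\partial$-closed form $\mu$ with $\|\mu\|\leq\delta^{-l-1}$.

H\"ormander's theorem states that for any plurisubharmonic $\varphi$ there is a solution of $\bar\partial v=\mu$ with
\[\int_M\|v\|^2e^{-\varphi}(1+\|z\|^2)^{-2}\leq\int_M\|\mu\|^2e^{-\varphi};\]
see \cite[Theorem 4.4.2]{Ho}, and \cite[Section 2.5]{JP} for Stein Riemann domains. Taking $e^{-\varphi}=\delta^{2l+4}$ and using (c) gives $\int\|v\|^2\delta^{2l+6}\leq1$.

Let $B$ be the ball of radius $\rho=\delta(p)/(k+1)$ about $p$. The interior estimate for $\bar\partial$ and \eqref{slow} give
\[\|v(p)\|\leq C\Big(\rho^{-n}\|v\|_{L^2(B)}+\rho\,\sup_B\|\mu\|\Big)\leq C'k^n\,\delta(p)^{-l-n-3}.\]
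Since $l+n+3=k$, we can take $\phi_\beta=b_\beta-v$.
\end{proof}

\subsection{Proof of Theorem \ref{one}}
Define numbers $H_k$ for $k\geq K$ by the recursion
\[H_k=C_0k^nA_k,\qquad A_k=a_k+e\sum_{l\geq1}(2ek)^l\sum_{j+i_1+\dots+i_l=k}H_j\,a_{i_1}\cdots a_{i_l},\]
in which all the indices $j,i_1,\dots,i_l$ are at least $K$. We construct a solution $f_\alpha=z+\sum_{k\geq K}f_{\alpha,k}t^k$ of \eqref{glue} with
\begin{equation}\label{bound}
\|f_{\alpha,k}\|\leq H_k\,\delta^{-k}\quad\text{on }U_\alpha.
\end{equation}

Suppose that the terms of order less than $k$ have been found, giving polynomials $f'_\alpha$ which satisfy \eqref{glue} modulo $t^k$. Let $\phi_{\alpha\beta}$ be the coefficient of $t^k$ in $f'_\alpha\circ T_{\alpha\beta}-f'_\beta$. The identity
\[f'_\alpha\circ T_{\alpha\kappa}-f'_\kappa=(f'_\alpha\circ T_{\alpha\beta}-f'_\beta)\circ T_{\beta\kappa}+(f'_\beta\circ T_{\beta\kappa}-f'_\kappa)\]
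shows that $\phi_{\alpha\beta}$ is an additive cocycle. By Taylor's formula,
\[\phi_{\alpha\beta}=T_{\alpha\beta,k}+\sum_{l\geq1}\ \sum_{j+i_1+\dots+i_l=k}\frac1{l!}\,D^lf_{\alpha,j}\,(T_{\alpha\beta,i_1},\dots,T_{\alpha\beta,i_l}).\]
At a point of $\supp\chi_\alpha$, apply Cauchy's estimate on the ball of radius $\delta/(k+1)$, using (b) and \eqref{slow}. Allowing a factor $l^l/l!\leq e^l$ for polarisation, the multilinear form $D^lf_{\alpha,j}/l!$ has norm at most
\[e\,(2ek)^l\,H_j\,\delta^{-j-l}.\]
By (d), the total power of $\delta$ in the corresponding term is $lm-k\geq m-k$. Thus $\|\phi_{\alpha\beta}\|\leq A_k\delta^{m-k}$ on $\supp\chi_\alpha\cap U_\beta$. Lemma \ref{cousin} now provides maps $f_{\alpha,k}$ satisfying \eqref{bound} and $f_{\beta,k}-f_{\alpha,k}=\phi_{\alpha\beta}$. This completes the inductive step.

It remains to show that $\sum H_kt^k$ is Borel-entire. Fix $R>0$ and put
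\[w_k=H_kR^k/k!,\qquad b=\sum_{i\geq0}a_{K+i}R^i/i!<\infty.\]
For each term in the recursion we have
\[j!\,(i_1-K)!\cdots(i_l-K)!\leq(k-Kl)!\leq k!\,(e/k)^{Kl}.\]
It follows that
\[w_k\leq C_0k^n\,\frac{a_kR^k}{k!}+\Big(\max_{j<k}w_j\Big)\cdot eC_0k^n\sum_{l\geq1}\Big(2ek\,b\,(eR/k)^K\Big)^l.\]
The first term is bounded, by (d). The factor multiplying the maximum is $O(k^{n+1-K})$, and so is less than $1/2$ for large $k$. Hence the sequence $w_k$ is bounded.

Since $R$ was arbitrary, \eqref{bound} shows that $f_\alpha\in\cE(U_\alpha)$. This proves the existence statement of Theorem \ref{one}. The rest is Proposition \ref{unique}. \qed

\section{Tau functions}\label{tausec}

In this section we prove Theorem \ref{two}. We assume that $\xi$ is a quadratic refinement, so that $\xi(-\gamma)=\xi(\gamma)$.

\subsection{Symmetries}

\begin{lemma}\label{even}
There is a homogeneous and even formal solution on $\cM$.
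\end{lemma}

\begin{proof}
The group $\bC^*\times\{\pm1\}$ acts by automorphisms of $\hG(\cM)$:
\[\hu^{\lambda,\pm}(p,t)=\lambda^{-1}\,\hu(\lambda p,\pm\lambda t).\]
This action preserves formal solutions. Indeed, $S^\flat(\lambda z,\lambda t)=\lambda S^\flat(z,t)$ for every $S$, and $\bS_{\lambda p}(\lambda r',\lambda r)=\bS_p(r',r)$. Also, by the symmetry of $\Omega$, the coefficient $s_{-\gamma}$ of $\bS_p(-r',-r)$ is minus the coefficient $s_\gamma$ of $\bS_p(r',r)$. Therefore
\[\bS_p(-r',-r)^\flat(z,-t)=\bS_p(r',r)^\flat(z,t).\]

Take any formal solution $\hu$ on $\cM$, and put $T^{\lambda,\pm}=(\hu^{\lambda,\pm})^{-1}\circ\hu$. We apply the proof of Proposition \ref{unique} with $\lambda$ as an additional parameter, using the germs $\lambda^{-1}u_{\pm\lambda_0r}(\lambda z,\pm\lambda t)$ for $\lambda$ near $\lambda_0$. This shows that $T^{\lambda,\pm}$ is Borel-entire, locally uniformly in $\lambda$. So its average $T$ over the compact group $U(1)\times\{\pm1\}$ lies in $\cE(\cM)$.

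Composition on the right with $\hu^{-1}$ is linear. Hence $T\circ\hu^{-1}$ is the average of the series $(\hu^{-1})^{\lambda,\pm}$, and is invariant. Its inverse $\hu\circ T^{-1}$ is then an invariant formal solution. Since its coefficients are holomorphic, invariance under $U(1)$ implies invariance under $\bC^*$.
\end{proof}

\subsection{The symplectic condition}

\begin{lemma}
There is a normalised formal solution on $\cM$.
\end{lemma}

\begin{proof}
Take $\hu=z+u_2t^2+\cdots$ as in Lemma \ref{even}, and write
\[\hu^*\varpi=\varpi+\sum_{g\geq1}\varpi_g\,t^{2g}.\]
By \eqref{flat} the forms $u_r^*\varpi$ agree on overlaps, so this series is Borel-entire by Lemma \ref{RS}. Each $\varpi_g$ is closed and homogeneous of degree $2-2g$. Hence $\varpi_g=d\eta_g$, where
\[\eta_1=\omega(u_2,dz),\qquad \eta_g=\frac{i_E\,\varpi_g}{2-2g}\quad(g\geq2).\]
The series $\eta=\sum\eta_gt^{2g}$ is again Borel-entire.

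We now use Moser's method. For $s\in[0,1]$ define a formal vector field $v_s=O(t^2)$ by
\[i_{v_s}(\varpi+s\,d\eta)=-\eta.\]
Its time one flow $T\in\hG(\cM)$ is homogeneous and even, and satisfies $T^*(\varpi+d\eta)=\varpi$. So $\hu\circ T$ is the required solution, provided that $T$ is Borel-entire.

To check this at a point $p$, use Lemma \ref{RS} to realise the coefficients of $\eta$ as global sections of $\cQ$. Make the same construction with local representatives, treating $t$ as a parameter. The vector fields are $O(t^2)$, so their flows exist for unit time on smaller sectorial neighbourhoods. By Gronwall's inequality these flows have asymptotic expansion $T$, and representatives which agree modulo $\cA_N$ give flows which agree modulo $\cA_N$. Thus $T$ is the expansion of an element of $\cG(S^1)$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}
Let $\hu=z-ty$ be normalised, and consider the one-form
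\[\Theta=\omega(y,dz)-\frac t2\,\omega(y,dy)=\sum_{g\geq1}\Theta_g\,t^{2g-1}.\]
Expanding $\frac12\omega(d\hu\wedge d\hu)$ gives $\hu^*\varpi=\varpi-t\,d\Theta$. So each $\Theta_g$ is closed. It is also homogeneous of degree $2-2g$. Since $Ey=-t\,\partial y/\partial t$, contraction with $E$ gives
\begin{equation}\label{P}
P:=i_E\Theta=\omega(y,z)+\frac12\,\omega\Big(y,\,t^2\frac{\partial y}{\partial t}\Big)=\sum_{g\geq1}P_g\,t^{2g-1}.
\end{equation}
Cartan's formula shows that $dP_g=(2-2g)\Theta_g$. Thus \eqref{tau} is solved by
\[dF_1=\frac{\Theta_1}{2\pi i},\qquad F_g=-\frac1{2\pi i}\cdot\frac{2g-1}{2g-2}\cdot P_g\quad(g\geq2).\]
This proves the theorem. \qed

\smallskip
For later use we note that the formula for $F_g$ is equivalent to
\begin{equation}\label{BF}
\cB F=-\frac1{2\pi i}\Big(\frac{d\,\cB P}{d\zeta}+\frac{\cB P-P_1}{\zeta}\Big).
\end{equation}

\section{The Borel plane}\label{borel}

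In this section we prove Theorem \ref{three}. We use \'Ecalle's majors \cite{Ec}, and the notion of endless continuation from \cite{CNP}. Fix $p=(Z,\Omega)$ and a solution $(u_r)$ of Problem \ref{RHP}. We set $z=Z$, so that sections of $\cQ$ are now represented by functions of $t$ alone.

\subsection{An algebra closed under jumps}
Put $y_r=(Z-u_r)/t$ and $Y_{r,\gamma}=\exp y_r(\gamma)$. If $s_\gamma$ are the coefficients of $\bS_p(r',r)$, the jump condition reads
\begin{equation}\label{yjump}
y_{r'}=y_r+\sum_\gamma s_\gamma\,\xi(\gamma)\,e^{-Z(\gamma)/t}\,Y_{r,\gamma}.
\end{equation}
Let $\cR$ be the algebra of families $f=(f_r)$, with $f_r\in\cQ(\bH_r)$, generated by
\[y_r(\beta),\qquad t^2\,\partial y_r(\beta)/\partial t,\qquad Y_{r,\beta}\qquad(\beta\in\Gamma).\]
By exponentiating and differentiating \eqref{yjump}, we see that each $f\in\cR$ satisfies a relation
\begin{equation}\label{fjump}
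f_{r'}=f_r+\sum_\gamma e^{-Z(\gamma)/t}\,f^\gamma_r\quad\text{on }\bH_r\cap\bH_{r'},
\end{equation}
with elements $f^\gamma\in\cR$ depending on the pair of rays. Here $\gamma$ runs over non-empty sums of active classes whose central charges lie between $r$ and $r'$. By Lemma \ref{RS}, each $f\in\cR$ has an expansion $\sum f_kt^k$ satisfying \eqref{gevrey} for some $N>0$. In particular $\cB f$ converges near the origin.

\subsection{Majors}
Let $\phi$ be a section of $\cQ$ over an open arc $I$ of length at most $\pi$. Fix $R>0$. For $\theta\in I$ choose a representative of $\phi$ modulo $\cA_N$ with $N>R$, and consider
\[\int_0^{\epsilon e^{i\theta}}e^{\zeta/t}\,\phi(t)\,\frac{dt}{t^2},\qquad\Re(\zeta e^{-i\theta})<0.\]
A change of $\epsilon$ or of the representative, or a small change of $\theta$, alters this by a function holomorphic on the disc $|\zeta|<R$. Since $I$ is an interval, we can correct the integrals by such functions so that they agree for nearby $\theta$. They then glue, because the set of $\theta\in I$ allowed for a given $\zeta$ is connected.

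Now let $R\to\infty$, subtracting polynomials to obtain convergence as in the Mittag-Leffler theorem. We get a holomorphic function $\check\phi$ on the union of the half-planes $\Re(\zeta e^{-i\theta})<0$ with $\theta\in I$. It is well-defined up to entire functions, and is called a major of $\phi$. The construction is linear and compatible with restriction. If $\Re(w/t)>0$ on $I$, then $\check\phi(\zeta-w)$ is a major of $e^{-w/t}\phi$.

For $f\in\cR$, the major $\check f_r$ is holomorphic on the complement of the closed ray $\bar r$.

\begin{lemma}\label{major}
Let $f\in\cR$.
\begin{itemize}
\item[(i)] Near the origin, $\check f_r(\zeta)+f_0/\zeta+\cB f(\zeta)\log\zeta$ is holomorphic.
\item[(ii)] Let $r,r'$ be non-active rays bounding a closed acute sector $\Delta$, and let $R>0$. Then on $\bC\setminus\Delta$,
\begin{equation}\label{majorjump}
\check f_{r'}(\zeta)=\check f_r(\zeta)+\sum_{|Z(\gamma)|\leq2R}\check f^\gamma_r(\zeta-Z(\gamma))+h(\zeta),
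\end{equation}
where the sum is finite, and $h$ extends holomorphically over the disc $|\zeta|<R$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take a small $\zeta_0\in r$ and consider $f_0+\int_0^{\zeta_0}e^{-w/t}\cB f(w)\,dw$. In the direction $r$ this has the same expansion as $f_r$, with bounds of the form \eqref{gevrey}. So the difference is exponentially small, and its major is holomorphic near $0$. Since $1/(w-\zeta)$ is a major of $e^{-w/t}$, we find that $\check f_r$ agrees, up to a function holomorphic at $0$, with
\[-\frac{f_0}\zeta+\int_0^{\zeta_0}\frac{\cB f(w)}{w-\zeta}\,dw.\]
This gives (i).

For (ii), the sum is finite because $\Delta$ is acute and $c(p)>0$. Near the bisector of $\Delta$, the omitted terms of \eqref{fjump} lie in $\cA_N$ for some $N>R$. Taking majors gives the claim on a half-disc, and it extends to the part of the disc outside $\Delta$ by analytic continuation.
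\end{proof}

Only finitely many invariants enter \eqref{majorjump} on each disc. This is why their growth plays no role.

\subsection{Endless continuation}
The idea is to keep each cut pointing away from the moving point $\zeta$. Rotating a cut creates new singularities by \eqref{majorjump}, but these are always further from $\zeta$ by a definite amount. We put $\Lambda_a=\emptyset$ for $a<0$.

\begin{prop}\label{endless}
Let $f\in\cR$ and $\zeta_0\neq0$, and let $r$ be a non-active ray making an angle less than $\pi/3$ with $-\zeta_0$. Then $\check f_r$ continues analytically along every path from $\zeta_0$ which has length at most $|\zeta_0|+a$ and avoids $\Lambda_{2a}$.
\end{prop}

\begin{proof}
If $a<0$ the path stays in the disc $|\zeta-\zeta_0|<|\zeta_0|$, which misses $\bar r$, so there is nothing to prove. Let $\mu_0>0$ be the least modulus of an active central charge. We take $a\geq0$, and assume inductively that the result holds, for all $f,\zeta_0$ and $r$, when $a$ is replaced by any number at most $a-\mu_0/2$.

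The path avoids $0$. Divide it into finitely many arcs, with initial points $\zeta_0,\zeta_1,\dots$, on each of which $\arg\zeta$ varies by less than $\epsilon$. Choose a non-active ray $r_i$ within an angle $\epsilon$ of $-\zeta_i$, and put $r_{-1}=r$. If $\epsilon$ is small, then $\check f_{r_i}$ is holomorphic along the $i$th arc, and $r_{i-1}$, $r_i$ and $-\zeta_i$ lie in a common sector $\Delta_i$ of angle less than $\pi/3$.

Take $R$ so large that the whole path lies in the disc $|\zeta|<R$. At $\zeta_i$, use \eqref{majorjump} to write $\check f_{r_{i-1}}$ as the sum of $\check f_{r_i}$, a function holomorphic on this disc, and finitely many terms
\[\check f^\gamma_{r_i}(\zeta-Z(\gamma)).\]
It suffices to continue each of these last terms along the rest of the path.

Write $\gamma=\gamma_1+\dots+\gamma_l$, where the $\gamma_j$ are active with $Z(\gamma_j)\in\Delta_i$, and put $\mu=\sum|Z(\gamma_j)|\geq\mu_0$. Translate the rest of the path by $-Z(\gamma)$, so that it starts at $\zeta'=\zeta_i-Z(\gamma)$. Then $-\zeta'\in\Delta_i$, so it makes an angle less than $\pi/3$ with $r_i$. Projecting onto the direction $-\zeta_i$ shows that
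\[|\zeta'|\geq|\zeta_i|+\mu/2.\]
The part of the path before $\zeta_i$ has length at least $|\zeta_0|-|\zeta_i|$. So the rest has length at most
\[|\zeta_i|+a\leq|\zeta'|+(a-\mu/2).\]
Finally, the translated path avoids $\Lambda_{2a-\mu}$, because $Z(\gamma)+\Lambda_{2a-\mu}\subset\Lambda_{2a}$. The inductive hypothesis therefore applies to $f^\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
Consider a path as in part (i), and a point $\zeta_0$ on it very close to the start. Let $f\in\cR$, and choose $r$ as in Proposition \ref{endless}. By Lemma \ref{major}(i), continuing $\check f_r$ once anti-clockwise around the circle $|\zeta|=|\zeta_0|$ changes it by $-2\pi i\,\cB f$. The path still has length less than $L$ if we insert this small circle. Applying Proposition \ref{endless} with and without the circle shows that $\cB f$ continues along the path. The components of $y$ are expansions of elements of $\cR$, and so is the series $P$ of \eqref{P}. Part (i) now follows from \eqref{BF}.

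For part (ii), fix $R>0$. Choose non-active rays $r$ and $r'$ slightly anti-clockwise and clockwise of $\ell$ respectively. Take them so close that all active central charges of modulus at most $2R$ in the sector $\Delta$ between them lie on $\ell$. The terms in \eqref{majorjump} can then be computed using $\bS_p(\ell)$ in place of $\bS_p(r',r)$.

The right-hand side of \eqref{majorjump} continues $\check f_{r'}$ across $r'$ from the outside of $\Delta$. By Lemma \ref{major}(i), this continuation equals $\check f_{r'}-2\pi i\,\cB f$ near the origin. Hence in the interior of $\Delta\cap\{|\zeta|<R\}$ we have
\[2\pi i\,\cB f(\zeta)=-\sum_\gamma\check f^\gamma_r(\zeta-Z(\gamma))+(\text{holomorphic}).\]
The cuts $Z(\gamma)+\bar r$ start on $\ell$ and leave it on the anti-clockwise side. So $\cB f$ continues along the clockwise side of $\ell$, with singularities only at the points $Z(\gamma)$. By Lemma \ref{major}(i) again, near such a point $w$,
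\begin{equation}\label{sing}
2\pi i\,\cB f(\zeta)=\sum_{Z(\gamma)=w}\Big(\frac{f_0^\gamma}{\zeta-w}+\cB f^\gamma(\zeta-w)\log(\zeta-w)\Big)+(\text{holomorphic}).
\end{equation}

It remains to compute the constants $f^\gamma_0$ for $f=P$. Since $p$ is generic, the functions $x_\gamma$ occurring in $\bS_p(\ell)$ Poisson commute. So $s_\gamma=-\DT(\gamma)\la\gamma,-\ra$, and the jump of $y$ across $\ell$ is
\[\nu=-\sum_{Z(\gamma)\in\ell}\xi(\gamma)\DT(\gamma)\,e^{-Z(\gamma)/t}\,Y_{r,\gamma}\cdot\la\gamma,-\ra.\]
By \eqref{P} the jump of $P$ is
\[\omega(\nu,Z)+\frac12\,\omega\Big(\nu,t^2\frac{\partial y_r}{\partial t}\Big)+\frac12\,\omega\Big(y_r,t^2\frac{\partial\nu}{\partial t}\Big)+\frac12\,\omega\Big(\nu,t^2\frac{\partial\nu}{\partial t}\Big).\]
The last term vanishes by genericity. In the two middle terms the coefficient of each exponential is $O(t)$, because $y_r=O(t)$. Therefore
\[P^\gamma_0=-\xi(\gamma)\DT(\gamma)Z(\gamma).\]
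Substituting \eqref{sing} into \eqref{BF} gives \eqref{pole}. \qed

\appendix

\section{Pseudoconvexity of the space of BPS structures}\label{stein}

Let $d(p)$ be the boundary distance on $\cM$, that is, the radius of the largest ball about $Z_p$ which lifts to a neighbourhood of $p$. Fact \ref{KS} says that $d\geq c$. A closely related bound in the opposite direction appears in \cite[Section 2.6]{KS2}.

\begin{prop}\label{steinprop}
The function $-\log c$ is plurisubharmonic on $\cM$, and $d=c$. Consequently each connected component of $\cM$ is a Stein manifold.
\end{prop}

\begin{proof}
Fix $p\in\cM$. By \eqref{support} we have $c(q)\geq c(p)-\|Z_q-Z_p\|$ for $q\in B_p$. Let $B$ be the ball of radius $c(p)/3$ about $p$. For $q\in B$ we have $c(q)>2c(p)/3$, and hence $B\subset B_q$.

Let $\Sigma$ be the set of classes which are active at some point of $B$. Applying \eqref{support} at $q$ gives
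\begin{equation}\label{inf}
c(q)=\inf_{\gamma\in\Sigma}\,|Z_q(\gamma)|/\|\gamma\|\quad\text{for all }q\in B.
\end{equation}
The set $\Sigma$ does not depend on $q$. So $c$ is Lipschitz on $B$, and $-\log c$ is a continuous supremum of pluriharmonic functions. This proves the first claim.

Next take a small $\epsilon>0$, and a class $\gamma$ which is active at $p$ and satisfies $|Z_p(\gamma)|<(1+\epsilon)c(p)\|\gamma\|$. The ratio $|z(\gamma)|/\|\gamma\|$ is the distance from $z$ to the hyperplane $z(\gamma)=0$. Move from $p$ a distance $c(p)/4$ towards this hyperplane. By \eqref{inf} we reach a point $p'$ with
\[c(p')\leq(3/4+\epsilon)\,c(p).\]
Iterating, we obtain a path from $p$ of length at most $c(p)/(1-4\epsilon)$ along which $c$ tends to zero. Since $c$ is continuous and positive, this path leaves every compact subset of $\cM$. So $d(p)\leq c(p)/(1-4\epsilon)$, and hence $d=c$.

The last claim is now Oka's theorem that a connected Riemann domain is Stein if $-\log d$ is plurisubharmonic \cite[Theorem 5.4.6]{Ho}.
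\end{proof}

\end{document}
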